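\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\eu}{eu}
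\DeclareMathOperator{\fpcy}{fpcy}
\newcommand{\fpk}{\textup{fp}\kappa}
\newcommand{\X}{{\mathbb X}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Lt}{\otimes^{L}}

\begin{document}

\title[Rationality of Hilbert series]
{Rationality of Hilbert series for noncommutative projective schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated graded module over a noetherian
connected graded algebra with a balanced dualizing complex has a
rational Hilbert series. In particular, over any field, a noetherian
Artin-Schelter Gorenstein algebra has finite integral Gelfand-Kirillov
dimension and finite Krull dimension. The proof shows that the
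associated noncommutative projective scheme has finite dimensional
Hochschild homology groups and a finitely generated numerical
Grothendieck group. As an application, we obtain the integrality of the
Frobenius-Perron Kodaira dimension for schemes defined by
Artin-Schelter Gorenstein algebras.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}
\label{sec0}

The Frobenius-Perron (``fp'') Kodaira dimension of a noncommutative
projective scheme was defined by Chen, Gao, Wicks, Zhang, Zhang and Zhu
\cite{CG}. For $\Proj A$, with $A$ a noetherian Artin-Schelter
Gorenstein algebra, they express it through the Gelfand-Kirillov
dimension of $A$, under the assumption that the Hilbert series of $A$
is rational \cite[Theorem 0.3]{CG}. Behind this assumption lies a basic
problem of the subject. Does a noncommutative projective scheme have a
Hilbert polynomial? Is its dimension, measured by growth, an integer,
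or even finite?

A finitely presented graded algebra can have an irrational Hilbert
series \cite{She}. For noetherian connected graded algebras, the main
general result is the theorem of Stephenson and Zhang \cite{StZ} that
the growth is subexponential. Rationality is known when more structure
is present: for algebras of finite global dimension and their factor
rings \cite{StZ}, for PI algebras and algebras with enough normal
elements (see \cite{Lo, StZ, Zh}), and for twisted homogeneous
coordinate rings \cite{AV, Kee}. These cases rely on finite free
resolutions, on hyperplane sections, or on an underlying commutative
scheme.

Our first goal is to solve the problem under the two standard
cohomological hypotheses of Artin and Zhang \cite{AZ}, which are
recalled in Section \ref{sec1}. The base field $\Bbbk$ is arbitrary.

\begin{theorem}[Theorem \ref{thm5.1}]
\label{thm0.1}
Let $A$ be a right noetherian connected graded algebra that satisfies
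the $\chi$ condition, and suppose that $\Proj A$ has finite
cohomological dimension.
\begin{enumerate}
\item[(1)]
There are positive integers $N$ and $e$ such that
$$(1-t^N)^e H_M(t)\in \Z[t,t^{-1}]$$
for every finitely generated graded right $A$-module $M$.
\item[(2)]
If $M\neq 0$ is such a module, then $\GKdim M$ is a nonnegative integer.
\item[(3)]
$\Kdim A\leq \GKdim A<\infty$.
\end{enumerate}
\end{theorem}

By \cite[Theorem 6.3]{VdB}, a noetherian connected graded algebra has a
balanced dualizing complex if and only if it satisfies these two
hypotheses on both sides. So the theorem covers all such algebras,
including the Artin-Schelter Gorenstein ones. To our knowledge, even
the finiteness of $\GKdim A$ was open in the Gorenstein case.

\begin{corollary}
\label{cor0.2}
Let $A$ be a noetherian Artin-Schelter Gorenstein algebra of injective
dimension $d$ and AS index $\ell$. Then $H_A(t)$ is rational,
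$$H_A(t^{-1})=(-1)^d\, t^{\ell}H_A(t),$$
and $\GKdim A$ is an integer congruent to $d$ modulo $2$.
\end{corollary}

In the commutative case the functional equation is due to Stanley
\cite{Sta}. Corollary \ref{cor0.2} removes the rationality hypothesis
from \cite[Theorem 0.3]{CG}, and gives an analogue of the integrality
of the classical Kodaira dimension.

\begin{corollary}
\label{cor0.3}
In Corollary \ref{cor0.2}, suppose also that $d\geq 2$, that $A$ is
generated in degree $1$, and that $\X:=\Proj A$ has finite homological
dimension. Then the fp Kodaira and fp anti-Kodaira dimensions of
$(D^b(coh(\X)),\cO)$ belong to $\{-\infty,0,1,2,\dots\}$. If
$\ell\neq 0$, exactly one of them is an integer, and it has the same
parity as the fp Calabi-Yau dimension.
\end{corollary}

Theorem \ref{thm0.1} comes from a finiteness theorem for the category
$\perf(\X)$ of perfect complexes. Part (2) below is a noncommutative
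form of the N\'eron-Severi theorem. No smoothness is assumed.

\begin{theorem}[Theorems \ref{thm4.2} and \ref{thm4.4}]
\label{thm0.4}
Let $A$ be as in Theorem \ref{thm0.1} and let $\X=\Proj A$.
\begin{enumerate}
\item[(1)]
The Hochschild homology $\HH_j(\perf(\X))$ is finite dimensional for all
$j$.
\item[(2)]
The numerical Grothendieck group of $\X$ is free abelian of finite rank.
\end{enumerate}
\end{theorem}

Our second goal is to treat traces of automorphisms, which are basic to
noncommutative invariant theory \cite{JiZ, JoZ}. Here the proof is
elementary, and the $\chi$ condition (which can fail for noetherian
algebras, see \cite{RS}) is replaced by the finiteness of a single
$\Ext$ group.

\begin{theorem}[Theorem \ref{thm3.2}]
\label{thm0.5}
Let $A$ be a noetherian connected graded algebra. Suppose that
$\cd(\Proj A)\leq c$ and $\dim \Ext^h_A(\Bbbk_A,A_A)<\infty$ for some
integers $h>c\geq 0$.
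\begin{enumerate}
\item[(1)]
For every graded automorphism $g$ of $A$, the series
$\sum_n \tr(g|_{A_n})t^n$ is rational.
\item[(2)]
If $\operatorname{char}\Bbbk=0$, then every nonzero finitely generated
graded left $A$-module has a rational Hilbert series and finite integral
Gelfand-Kirillov dimension.
\end{enumerate}
\end{theorem}

The main idea is the following. We compute Hochschild homology using
only the objects $\cO,\cO(-1),\cO(-2),\dots$. The shift $s=(-1)$ then
turns each homology group into a finitely generated module over the
polynomial ring $\Bbbk[s]$. On the other hand $s$ acts invertibly, so
this module is torsion. A polynomial that kills the class of $\cO$ is a
recurrence for all Hilbert functions, with values taken in $\Bbbk$. In
characteristic $p$ we pass from congruences to equalities by means of a
linear bound on the length of a Witt vector version of $\HH_0$.

Some ingredients are borrowed. The use of truncated resolutions of
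$\Bbbk$ in Lemma \ref{lem1.5} follows Bondal and Van den Bergh
\cite[Section 4]{BV}. Factoring Euler characteristics through $\HH_0$ is
the principle of the noncommutative Riemann-Roch theorem \cite{Shk}.
For smooth and proper dg categories, finite generation of the numerical
Grothendieck group was proved by Tabuada \cite{Ta}, who used periodic
topological cyclic homology in positive characteristic. Our categories
need not be smooth, and their total Hochschild homology can be infinite
dimensional.

We do not settle the problem for all noetherian algebras.

\begin{question}
\label{que0.6}
Does Theorem \ref{thm0.1} hold for a noetherian connected graded algebra
with no cohomological hypothesis?
\end{question}

Section \ref{sec1} fixes notation and collects preliminary facts. The key
finiteness statement is proved in Section \ref{sec2}. We deduce Theorem
\ref{thm0.5} in Section \ref{sec3} and Theorem \ref{thm0.4} in Section
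\ref{sec4}. Theorem \ref{thm0.1} and its corollaries are proved in Section
\ref{sec5}. Section \ref{sec6} is an appendix containing the Witt vector
argument, which is needed only in positive characteristic.

\section{Preliminaries and definitions}
\label{sec1}

Throughout, $A=\Bbbk\oplus A_1\oplus A_2\oplus\cdots$ is a right
noetherian connected graded algebra and $\fm=A_{\geq 1}$. Modules and
bimodules are $\Z$-graded, and modules are right modules unless stated
otherwise. We put $M(n)_i=M_{n+i}$. The symbols $\Hom_A$ and $\Ext_A$
denote the graded functors, summed over all shifts.

\subsection{Hilbert series}
The Hilbert series of a locally finite module $M$ is
$H_M(t)=\sum_n (\dim M_n)t^n$. The next lemma is essentially contained in
\cite{StZ}.

\begin{lemma}
\label{lem1.1}
Let $M\neq 0$ be a finitely generated left or right $A$-module. Suppose
that $H_M(t)$ is rational over some field of characteristic zero. Then
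$H_M(t)\in{\mathbb Q}(t)$, its nonzero poles are roots of unity, and
$\GKdim M$ is the order of its pole at $t=1$.
\end{lemma}

\begin{proof}
A recurrence for the integers $\dim M_n$ is a solution of a linear
system over ${\mathbb Q}$, so $H_M(t)\in{\mathbb Q}(t)$. By Fatou's
lemma on integer power series, the inverses of its nonzero poles are
algebraic integers. They form a Galois stable set. By
\cite[Theorem 0.1]{StZ} we have $\limsup_n (\dim A_n)^{1/n}\leq 1$, so
they have absolute value at most $1$. By Kronecker's theorem they are
roots of unity. Thus $\dim M_n$ is a nonnegative quasi-polynomial for
$n\gg 0$, and the last assertion follows.
\end{proof}

\subsection{Noncommutative projective schemes}
Let $\Gamma M$ be the submodule of elements of $M$ killed by some
$A_{\geq r}$. We call $M$ {\it torsion} if $\Gamma M=M$, and
{\it torsionfree} if $\Gamma M=0$. The derived functors of $\Gamma$ are
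denoted by $H^i_{\fm}$. Let $\X=\Proj A$ be the quotient of the module
category $\Gr A$ by the torsion modules, let $\pi$ be the quotient
functor, and let $coh(\X)$ be the subcategory of noetherian objects. Put
$\cO=\pi A$ and $H^i(\X,\cF)=\Ext^i_{\X}(\cO,\cF)$.

We write $\cd \X\leq c$ if $H^i(\X,-)=0$ for all $i>c$. The algebra $A$
satisfies the {\it $\chi$ condition} if $\Ext^i_A(\Bbbk,M)$ is finite
dimensional for all $i$ and all finitely generated $M$. A noetherian
algebra $A$ is {\it Artin-Schelter Gorenstein}, of injective dimension
$d$ and AS index $\ell$, if on each side it has injective dimension $d$,
$\Ext^d_A(\Bbbk,A)\cong \Bbbk(\ell)$, and $\Ext^i_A(\Bbbk,A)=0$ for
$i\neq d$.

\begin{lemma}\cite[Sections 3 and 7]{AZ}
\label{lem1.2}
\begin{enumerate}
\item[(1)]
Every injective module is the direct sum of a torsion injective and a
torsionfree injective. The injective objects of $\X$ are the images of
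the torsionfree injectives $Y$, and
$\Hom_{\Gr A}(M,Y)=\Hom_{\X}(\pi M,\pi Y)$ for such $Y$ and all $M$.
\item[(2)]
There is an exact sequence
$$0\to H^0_{\fm}(M)_n\to M_n\to H^0(\X,\pi M(n))\to H^1_{\fm}(M)_n\to 0,$$
and $H^i(\X,\pi M(n))\cong H^{i+1}_{\fm}(M)_n$ for $i\geq 1$.
\item[(3)]
Suppose that $A$ satisfies $\chi$ and that $M$ is finitely generated.
Then each $H^i(\X,\pi M)$ is finite dimensional, and for each $i$ we have
$H^i_{\fm}(M)_n=0$ when $n\gg 0$.
\end{enumerate}
\end{lemma}

Call a left module $L$ {\it Tor-finite} if $\Tor_i^A(\Bbbk,L)$ is finite
dimensional for every $i$. The minimal free resolution $P\to \Bbbk_A$ has
finitely generated terms, so finite dimensional left modules are
Tor-finite.

\begin{hypothesis}
\label{hyp1.3}
There are integers $h>c\geq 0$ such that
\begin{enumerate}
\item[(a)] $\cd \X\leq c$,
\item[(b)] $\Ext^h_A(\Bbbk,A)$ is finite dimensional, and
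\item[(c)] the left module $\Ext^i_A(\Bbbk,A)$ is Tor-finite for all $i<h$.
\end{enumerate}
\end{hypothesis}

This holds in the setting of Theorem \ref{thm0.1}. It also holds in the
setting of Theorem \ref{thm0.5}, since there $\Ext^i_A(\Bbbk,A)$ is a
subquotient of the noetherian left module $\Hom_A(P_i,A)$.
{\it We assume Hypothesis \ref{hyp1.3} from now on.}

\subsection{The complex of sections}
Choose an injective resolution $A\to J$ in the category of graded
$A$-bimodules. Each $J^i$ is injective as a right module, because
restriction has the exact left adjoint $A\otimes_{\Bbbk}-$. Taking torsion
on the right gives an exact sequence of complexes of bimodules
\begin{equation}
\label{E1.3.1}\tag{E1.3.1}
0\to E\to J\to I\to 0,\qquad E:=\Gamma J,\quad I:=J/\Gamma J.
\end{equation}
Let $\eta:A\to I$ be the induced map. By Lemma \ref{lem1.2}, $\pi I$ is an
injective resolution of $\cO$ and $H^i(I)_n=H^i(\X,\cO(n))$. Moreover,
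$H^i(E)=H^i_{\fm}(A)$ vanishes for $i>c+1$.

\begin{lemma}
\label{lem1.4}
Let $L$ be a complex of left modules with $\Bbbk\Lt_A L=0$. Then
$T\Lt_A L=0$ for every complex $T$ with bounded torsion cohomology.
\end{lemma}

\begin{proof}
By truncation we may assume that $T$ is a torsion module. It is then a
filtered union of finite dimensional modules, each of which is an
iterated extension of shifts of $\Bbbk$.
\end{proof}

Let $\perf(\X)$ be the thick subcategory of $D^+(\X)$ generated by all
$\cO(n)$, $n\in\Z$.

\begin{lemma}
\label{lem1.5}
\begin{enumerate}
\item[(1)] $\Bbbk\Lt_A I=0$.
\item[(2)] The objects $\cO(-i)$, $i\geq 0$, generate $\perf(\X)$ as a
thick subcategory.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\geq 1$, let $P_{\leq m}$ be the subcomplex $P_m\to\cdots\to P_0$ of
$P$, and let $K_m=\ker(P_m\to P_{m-1})$. Since $\pi\Bbbk=0$, we have
$\pi P_{\leq m}\cong \pi K_m[m]$.

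(1) The complex $P_{\leq m}\otimes_A I$ is bounded below and consists of
torsionfree injectives. Its image in $D^+(\X)$ is isomorphic to
$\pi P_{\leq m}$. Hence
$$H^i(P_{\leq m}\otimes_A I)_n=H^{i+m}(\X,\pi K_m(n)),$$
which is zero when $m>c-i$. Taking the union over $m$ shows that
$P\otimes_A I$ is acyclic.

(2) Take $m>c$ and put $S=P_{\leq m}/P_0$. In the triangle
$$\pi S[-1]\to \cO\to \pi K_m[m]\to \pi S$$
the second map lies in $H^m(\X,\pi K_m)=0$. So $\cO$ is a direct summand
of $\pi S[-1]$, whose terms are finite sums of objects $\cO(-w)$ with
$w\geq 1$. Shifting this statement and using induction on $n$, we obtain
every $\cO(n)$ with $n>0$.
\end{proof}

\section{A twisted Hochschild complex}
\label{sec2}

The aim of this section is to prove Proposition \ref{pro2.3}, on which the
rest of the paper depends.

\begin{definition}
\label{def2.1}
Let $s$ be an indeterminate. For a bimodule $L$ and $n\geq 0$, put
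$$C_n(L)=\Bbbk[s]\otimes (L\otimes \fm^{\otimes n})_0,$$
where the subscript $0$ denotes the part of internal degree zero. Define a
$\Bbbk[s]$-linear differential on homogeneous tensors by
\begin{align*}
b(x\otimes a_1\otimes\cdots\otimes a_n)
={}& s^{\deg a_1}\, xa_1\otimes a_2\otimes\cdots\otimes a_n\\
&+\sum_{i=1}^{n-1}(-1)^i\, x\otimes a_1\otimes\cdots\otimes
a_ia_{i+1}\otimes\cdots\otimes a_n\\
&+(-1)^n\, a_nx\otimes a_1\otimes\cdots\otimes a_{n-1}.
\end{align*}
If $L$ is a complex of bimodules, $C(L)$ denotes the direct sum total
complex, with $C_n(L^i)$ in homological degree $n-i$.
\end{definition}

This is the degree zero part of the normalized Hochschild complex with
coefficients in $L[s]$, where the right action is twisted by
$a\mapsto s^{\deg a}a$. In particular $b^2=0$.

\begin{lemma}
\label{lem2.2}
\begin{enumerate}
\item[(1)]
The functor $C$ is exact, commutes with filtered unions, and preserves
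quasi-isomorphisms.
\item[(2)]
$C(L)/sC(L)$ computes $(\Bbbk\Lt_A L)_0$.
\item[(3)]
If $L\fm=0$, then
$H_jC(L)\cong \Bbbk[s]\otimes H_j(\Bbbk\Lt_A L)_0$.
\item[(4)]
If $H^i(L)=0$ for $i>c$, then $H_jC(L)=0$ for $j<-c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter $C(L)$ by the number $n$ of tensor factors. The filtration is
increasing, bounded below and exhaustive, and its quotients are shifts of
$\Bbbk[s]\otimes(L\otimes\fm^{\otimes n})_0$ with the differential of $L$.
This proves (4) and the last claim in (1). The other claims in (1) are
clear.

Since $\deg a_1>0$, the first term of $b$ vanishes modulo $s$. After moving
$x$ to the end of the tensor, the remaining terms form the bar
differential that computes $\Bbbk\Lt_A L$. This proves (2). If $L\fm=0$,
the first term of $b$ is already zero, which gives (3).
\end{proof}

For a graded automorphism $g$ of $A$, let $L^g$ be $L$ with the right
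action $x\cdot a=xg(a)$. For degree reasons, $C(A^g)$ is $\Bbbk[s]$,
concentrated in homological degree zero.

\begin{proposition}
\label{pro2.3}
For every graded automorphism $g$ of $A$ and every $j\in\Z$, the vector
space $H_jC(I^g)$ is finite dimensional.
\end{proposition}

\begin{proof}
{\bf Step 1: a filtration of $E$.} For $r\geq 0$, let
$$E_r=\{x\in J\mid xA_{\geq r}=0\}\cong\Hom_A(A/A_{\geq r},J).$$
These are subcomplexes of bimodules, $E_0=0$, their union is $E$, and
$E_{r+1}\fm\subseteq E_r$. As the terms of $J$ are injective right modules,
there is an isomorphism of complexes of left modules
$$E_{r+1}/E_r\cong \Hom_A(A_{\geq r}/A_{\geq r+1},J)\cong
\Hom_A(\Bbbk,J)(r)^{\oplus \dim A_r}.$$
Let $F_r=\tau_{\leq h}E_r$ be the canonical truncation, a subcomplex of
$E_r$, and put $G_r=F_{r+1}/F_r$. The union of the $F_r$ is
$\tau_{\leq h}E$, which is quasi-isomorphic to $E$ because $h\geq c+1$.

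Since $F_{r+1}\cap E_r=F_r$, the complex $G_r$ is a subcomplex of
$\tau_{\leq h}(E_{r+1}/E_r)$, and the two agree in cohomological degrees
less than $h$. Therefore $G_r\fm=0$, the cohomology of $G_r$ lies in degrees
$0,\dots,h$, and
\begin{equation}
\label{E2.3.1}\tag{E2.3.1}
H^i(G_r)\subseteq \Ext^i_A(\Bbbk,A)(r)^{\oplus \dim A_r},
\quad\text{with equality for } i<h.
\end{equation}

{\bf Step 2: only finitely many layers contribute.} Fix $j$. We claim that
$H_j(\Bbbk\Lt_A G_r)_0$ is finite dimensional for all $r$ and is zero for
$r\gg 0$. Its dimension is at most
$$\sum_{i=0}^h \dim \Tor^A_{i+j}(\Bbbk,H^i(G_r))_0.$$
For $i<h$, by \eqref{E2.3.1}, the $i$th space in this sum is a finite direct
sum of copies of $\Tor^A_{i+j}(\Bbbk,\Ext^i_A(\Bbbk,A))_r$. By Hypothesis
\ref{hyp1.3}(c), it is finite dimensional and is zero for $r\gg 0$.

Now let $i=h$. Let $D$ be the set of degrees in which $\Ext^h_A(\Bbbk,A)$ is
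nonzero. By Hypothesis \ref{hyp1.3}(b), $D$ is finite, and $H^h(G_r)$ has a
finite filtration with quotients $\Bbbk(r-w)$, where $w\in D$. The space
$$\Tor^A_{h+j}(\Bbbk,\Bbbk(r-w))_0=\Tor^A_{h+j}(\Bbbk,\Bbbk)_{r-w}$$
is finite dimensional, and is zero for all $w\in D$ when $r\gg 0$. The claim
follows.

{\bf Step 3: finite generation.} By Step 2 and Lemma \ref{lem2.2}(3),
$H_jC(G_r^g)$ is a finitely generated $\Bbbk[s]$-module, and it vanishes for
$r\gg 0$. From the exact sequences
$$H_jC(F_r^g)\to H_jC(F_{r+1}^g)\to H_jC(G_r^g)$$
we see that every $H_jC(F_r^g)$ is finitely generated, and that the first map
is surjective for $r\gg 0$. Hence the direct limit $H_jC(E^g)$ is finitely
generated. This holds for all $j$. Since $C(J^g)$ is quasi-isomorphic to
$C(A^g)=\Bbbk[s]$, the sequence \eqref{E1.3.1} shows that $H_jC(I^g)$ is a
finitely generated $\Bbbk[s]$-module.

{\bf Step 4: torsion.} Multiplication by $s$ is injective on $C(I^g)$. Its
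cokernel is acyclic by Lemmas \ref{lem2.2}(2) and \ref{lem1.5}(1). So $s$ acts
bijectively on $H_jC(I^g)$. A finitely generated $\Bbbk[s]$-module with this
property has no nonzero free summand, and is therefore finite dimensional.
\end{proof}

\begin{example}
\label{ex2.4}
Let $A=\Bbbk[x]$ with $\deg x=1$, and let $g(x)=\lambda x$. Then $I$ is
quasi-isomorphic to $\Bbbk[x,x^{-1}]$, and
$b(x^{-w}\otimes x^w)=(\lambda s)^w-1$. Thus
$H_0C(I^g)=\Bbbk[s]/(1-\lambda s)$. The annihilator of the class of $1$ is
generated by the denominator of $\sum_n\tr(g|_{A_n})s^n=(1-\lambda s)^{-1}$.
\end{example}

\section{Rationality of trace series}
\label{sec3}

In this section we show that Example \ref{ex2.4} is typical. Let $M$ be a
finitely generated Tor-finite left module. Define a bimodule
$R=\bigoplus_{w\in\Z}R_w$ by
$$R_w=\prod_{n\geq 0}\Hom_{\Bbbk}(M_n,M_{n+w})\Big/
\bigoplus_{n\geq 0}\Hom_{\Bbbk}(M_n,M_{n+w}).$$
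For $\phi=(\phi_n)$ and homogeneous $a\in A$, the actions are
$(a\phi)_n=a\circ\phi_n$ and $(\phi a)_n=\phi_{n+\deg a}\circ a$.

\begin{lemma}
\label{lem3.1}
Every bimodule map $A^g\to R$ factors through $\eta:A^g\to I^g$ in the derived
category of graded bimodules.
\end{lemma}

\begin{proof}
As a left module, $R$ is the graded product of the modules
$M_n^*\otimes M(n)$ modulo their direct sum. Each $P_i$ is finitely generated
and free, so $P_i\otimes_A-$ commutes with products. Therefore
$$\Tor_i^A(\Bbbk,R)_w=\prod_{n\geq 0}M_n^*\otimes\Tor_i^A(\Bbbk,M)_{n+w}
\Big/\bigoplus_{n\geq 0}M_n^*\otimes\Tor_i^A(\Bbbk,M)_{n+w}.$$
This is zero, as $M$ is Tor-finite. By Lemma \ref{lem1.4}, $E\Lt_A R=0$. By
\eqref{E1.3.1}, the map $\eta\otimes 1:R\to I\Lt_A R$ is an isomorphism. By
naturality, a map $A^g\to R$ equals the composite
\[
A^g\to I^g=I\Lt_A A^g\to I\Lt_A R\xrightarrow{(\eta\otimes 1)^{-1}} R.
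\qedhere
\]
\end{proof}

\begin{theorem}
\label{thm3.2}
Assume Hypothesis \ref{hyp1.3}, and let $g$ be a graded automorphism of $A$.
There is a nonzero polynomial $f\in\Bbbk[t]$ with the following property. Let
$M$ be a finitely generated Tor-finite left module, and let $\gamma:M\to M$ be a
graded linear map with $\gamma(am)=g(a)\gamma(m)$ for all $a\in A$, $m\in M$.
Then
$$f(t)\sum_n \tr(\gamma|_{M_n})\,t^n\in\Bbbk[t,t^{-1}].$$
\end{theorem}

\begin{proof}
By Proposition \ref{pro2.3}, some nonzero $f(s)=\sum_i f_is^i$ kills the class of
$\eta(1)$ in $H_0C(I^g)$. View $\gamma$ as an element of $R_0$. Then
$a\mapsto a\gamma$ is a bimodule map $A^g\to R$. By Lemmas \ref{lem3.1} and
\ref{lem2.2}(1), $f(s)$ kills the class of $\gamma$ in $H_0C(R)$.

Define a linear map
$$\tau:C_0(R)=\Bbbk[s]\otimes R_0\to
\prod_{n\geq 0}\Bbbk\Big/\bigoplus_{n\geq 0}\Bbbk,
\qquad \tau(s^i\otimes\phi)_n=\tr(\phi_{n-i})\quad (n\gg 0).$$
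Let $\phi\in R_{-w}$ and $a\in A_w$, with $w>0$. Then
$b(\phi\otimes a)=s^w\phi a-a\phi$, and
$$\tau(b(\phi\otimes a))_n=
\tr\big((\phi_n\circ a)|_{M_{n-w}}\big)-\tr\big((a\circ\phi_n)|_{M_n}\big)=0.$$
Since $\tau$ turns multiplication by $s$ into the shift of sequences, it kills
all boundaries. Hence $\tau(f(s)\otimes\gamma)=0$. This says that
$\sum_i f_i\tr(\gamma|_{M_{n-i}})=0$ for $n\gg 0$, as required.
\end{proof}

Over a left noetherian algebra every finitely generated left module is
Tor-finite. So Theorem \ref{thm0.5}(1) is the case $M=A$, $\gamma=g$. Theorem
\ref{thm0.5}(2) follows from the case where $g$ and $\gamma$ are the identity,
together with Lemma \ref{lem1.1}.

\section{Invariants of the category of perfect complexes}
\label{sec4}

In characteristic $p$, Theorem \ref{thm3.2} controls a Hilbert function only
modulo $p$. To go further we identify $C(I)$ with the Hochschild complex of
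$\X$. We refer to \cite{Ke} for dg categories and their Hochschild homology.

\subsection{Hochschild homology}
We enhance $D^+(\X)$, and hence $\perf(\X)$, by the dg category of bounded below
complexes of torsionfree injective modules. Consider the graded dg algebra
$$Q=\bigoplus_{n\in\Z}\Hom^{\bullet}_{\Gr A}(I,I(n)).$$
Left multiplication on $I$ gives a map of dg algebras $A\to Q$. Since $\eta(1)$
commutes with $A$, evaluation at $\eta(1)$ is a map $Q\to I$ of complexes of
$A$-bimodules. It is a quasi-isomorphism by Lemma \ref{lem1.2}(1), because
$\pi\eta$ is one.

Let $\cA$ and $\cQ$ be the categories with objects $0,1,2,\dots$ in which the
morphisms from $j$ to $i$ are
$$\cA(j,i)=A_{j-i}\quad\text{and}\quad \cQ(j,i)=Q_{j-i}.$$
Thus $\cQ$ is the full dg subcategory on the objects $I(-i)$, $i\geq 0$, and
there is a dg functor $\cA\to\cQ$. By Lemma \ref{lem1.5}(2), $\perf(\X)$ is
equivalent to the category $\perf(\cQ)$ of perfect right $\cQ$-modules.

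\begin{lemma}
\label{lem4.1}
The multiplication map $\cQ\Lt_{\cA}\cQ\to\cQ$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Right $\cA$-modules are the same as $A$-modules concentrated in nonnegative
degrees. For a complex $L$ of such modules,
$$L\Lt_{\cA}\cQ(j,-)\cong (L\Lt_A Q)_j,$$
as one sees by resolving $L$ by the representable modules $A(-i)$, $i\geq 0$.
The map $\cA(-,i)\to\cQ(-,i)$ is $A(-i)\to Q(-i)_{\geq 0}$. By \eqref{E1.3.1},
its cone has bounded torsion cohomology. By Lemmas \ref{lem1.4} and
\ref{lem1.5}(1), this cone is killed by $-\Lt_A Q$. Hence
$\cQ=\cA\Lt_{\cA}\cQ\to\cQ\Lt_{\cA}\cQ$ is a quasi-isomorphism. Multiplication is
a left inverse of this map.
\end{proof}

\begin{theorem}
\label{thm4.2}
Assume Hypothesis \ref{hyp1.3}. Then $\HH_j(\perf(\X))\cong H_jC(I)$. This space
is finite dimensional for all $j$ and is zero for $j<-c$.
\end{theorem}

\begin{proof}
By Morita invariance, Lemma \ref{lem4.1}, and the cyclic invariance of Hochschild
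homology with coefficients,
\begin{equation}
\label{E4.2.1}\tag{E4.2.1}
\HH(\perf(\X))\simeq \HH(\cQ)\simeq \HH(\cQ;\cQ\Lt_{\cA}\cQ)\simeq \HH(\cA;\cQ).
\end{equation}
The $n$th term of the normalized complex for $\HH(\cA;\cQ)$ is
$$\bigoplus_{0\leq i_0<i_1<\cdots<i_n}
Q_{i_0-i_n}\otimes A_{i_1-i_0}\otimes\cdots\otimes A_{i_n-i_{n-1}}.$$
Record the index $i_0$ by the monomial $s^{i_0}$. The other indices are then
determined by the degrees of the tensor factors, so this term is $C_n(Q)$. The
first face map replaces $i_0$ by $i_1=i_0+\deg a_1$, and the other face maps
preserve $i_0$. So the complex is exactly $C(Q)$, which is quasi-isomorphic to
$C(I)$. Now apply Proposition \ref{pro2.3} and Lemma \ref{lem2.2}(4).
\end{proof}

\subsection{The numerical Grothendieck group}
Write $\eu(Y)\in\Z$ for the Euler characteristic of a complex $Y$ of vector
spaces with finite dimensional total cohomology. A dg module is called
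{\it proper} if all of its values are such complexes. In the next lemma, $\cA$
and $\cQ$ are arbitrary.

\begin{lemma}
\label{lem4.3}
Let $\cA$ be a small $\Bbbk$-linear category, and let $\cA\to\cQ$ be a dg functor
that is the identity on objects. Suppose that
\begin{enumerate}
\item[(a)] $\cQ\Lt_{\cA}\cQ\to\cQ$ is a quasi-isomorphism,
\item[(b)] for some $c$, all morphism complexes of $\cQ$ have zero cohomology in
degrees greater than $c$, and
\item[(c)] $\HH_j(\cQ)$ is finite dimensional for all $j$.
\end{enumerate}
Then there is an integer $B$ such that, for all perfect right $\cQ$-modules
$U_1,\dots,U_n$ and all proper left $\cQ$-modules $V_1,\dots,V_n$, the integer
matrix $\big(\eu(U_i\Lt_{\cQ}V_j)\big)_{n\times n}$ has rank at most $B$.
\end{lemma}

\begin{proof}
Suppose that $\operatorname{char}\Bbbk=0$. The functor
$-\Lt_{\cQ}V_j:\perf(\cQ)\to\perf(\Bbbk)$ induces a linear map
$\HH_0(\cQ)\to\HH_0(\Bbbk)=\Bbbk$. By naturality, it sends the Chern character of
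$U_i$ to that of $U_i\Lt_{\cQ}V_j$, which is the Euler characteristic; see
\cite{Shk}. So we can take $B=\dim\HH_0(\cQ)$. The case of positive
characteristic is treated in Appendix A.
\end{proof}

Suppose now that $A$ satisfies $\chi$. For $\cE\in\perf(\X)$ and
$\cF\in coh(\X)$, the integer
$$\langle\cE,\cF\rangle=\sum_i(-1)^i\dim\Ext^i_{\X}(\cE,\cF)$$
is defined, by Lemma \ref{lem1.2}(3) and the finiteness of $\cd\X$. The
{\it numerical Grothendieck group} $K_0^{num}(\X)$ is the quotient of
$K_0(\perf(\X))$ by the classes that pair to zero with every $\cF$.

\begin{theorem}
\label{thm4.4}
If $A$ satisfies $\chi$ and $\cd\X<\infty$, then $K_0^{num}(\X)$ is free abelian
of finite rank.
\end{theorem}

\begin{proof}
The functor $\cA\to\cQ$ attached to $A$ satisfies the hypotheses of Lemma
\ref{lem4.3}, by Lemma \ref{lem4.1}, Hypothesis \ref{hyp1.3}(a) and Theorem
\ref{thm4.2}. Each $\cF\in coh(\X)$ defines a proper left $\cQ$-module
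$V=\operatorname{RHom}_{\X}(-,\cF)^*$, and
$\eu(\cE\Lt_{\cQ}V)=\langle\cE,\cF\rangle$ for perfect $\cE$. Hence the
functionals $\langle-,\cF\rangle$ span a ${\mathbb Q}$-vector space of some
dimension $\rho\leq B$. A basis chosen among them embeds $K_0^{num}(\X)$ in
$\Z^{\rho}$.
\end{proof}

\section{Hilbert series and Kodaira dimension}
\label{sec5}

\subsection{Proof of Theorem \ref{thm0.1}}
We prove a slightly more precise statement.

\begin{theorem}
\label{thm5.1}
Let $A$ be a right noetherian connected graded algebra satisfying $\chi$, with
$\cd(\Proj A)<\infty$. There are positive integers $N$ and $e$ such that the
following hold for every nonzero finitely generated module $M$.
\begin{enumerate}
\item[(1)] $(1-t^N)^eH_M(t)\in\Z[t,t^{-1}]$.
\item[(2)] $\GKdim M$ is the order of the pole of $H_M(t)$ at $t=1$.
\item[(3)] $\Kdim M\leq\GKdim M$.
\item[(4)] The Laurent expansion of $H_M(t)$ at $t=\infty$ is
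$\sum_i(-1)^iH_{H^i_{\fm}(M)}(t)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1,2) Since $\langle\cE(-1),\cF\rangle=\langle\cE,\cF(1)\rangle$, the shift $(-1)$
induces an automorphism $\theta$ of $K_0^{num}(\X)$. By Theorem \ref{thm4.4}, we
can form the nonzero polynomial $f(t)=\det(1-t\theta)\in\Z[t]$. Put
$$p_M(n)=\sum_i(-1)^i\dim H^i(\X,\pi M(n))=\langle\theta^n[\cO],\pi M\rangle
\qquad (n\in\Z).$$
Write $f(t)=\sum_i f_it^i$. The Cayley-Hamilton theorem gives
\begin{equation}
\label{E5.1.1}\tag{E5.1.1}
\sum_i f_i\,p_M(n-i)=0\quad\text{for all } n\in\Z.
\end{equation}
By Lemma \ref{lem1.2}(2),
\begin{equation}
\label{E5.1.2}\tag{E5.1.2}
\dim M_n-p_M(n)=\sum_{i=0}^{c+1}(-1)^i\dim H^i_{\fm}(M)_n.
\end{equation}
The right side is zero for $n\gg 0$, by Lemma \ref{lem1.2}(3). Thus
$f(t)H_M(t)\in\Z[t,t^{-1}]$.

By Lemma \ref{lem1.1}, part (2) holds, and the nonzero poles of $H_M(t)$ are roots
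of unity. They are also roots of $f$, and have order at most $\deg f$. So part (1)
holds with $e=\max\{1,\deg f\}$, and with $N$ a common multiple of the orders of
the roots of unity at which $f$ vanishes.

(3) For a finitely generated module $L$ with $\GKdim L\leq\delta$, put
$$\varepsilon_{\delta}(L)=N^e\cdot\big((1-t)^{\delta}H_L(t)\big)\big|_{t=1}.$$
By parts (1,2), this is a nonnegative integer, and for $L\neq 0$ it is positive
exactly when $\GKdim L=\delta$. It is additive on exact sequences. Take
$\delta=\GKdim M$. In any descending chain of graded submodules of $M$, all but
finitely many factors are then zero or have Gelfand-Kirillov dimension less than
$\delta$. By induction on $\delta$, the lattice of graded submodules of $M$ has
deviation at most $\delta$. Taking leading terms is a strictly increasing map from
the lattice of all submodules to the lattice of graded submodules. Hence
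$\Kdim M\leq\delta$.

(4) Let $Y(t)\in\Z((t^{-1}))$ be the series in the statement. By \eqref{E5.1.2},
$H_M(t)-Y(t)=\sum_{n\in\Z}p_M(n)t^n$ as doubly infinite formal series. By
\eqref{E5.1.1}, the right side is killed by $f(t)$. Therefore $f(t)Y(t)$ equals the
Laurent polynomial $f(t)H_M(t)$, which is the assertion.
\end{proof}

\subsection{Artin-Schelter Gorenstein algebras}

\begin{proof}[Proof of Corollary \ref{cor0.2}]
By \cite[Corollary 4.14]{Ye}, $A$ has a balanced dualizing complex. By
\cite[Theorem 6.3]{VdB}, Theorem \ref{thm5.1} applies. The Gorenstein condition,
applied to a composition series of each $A/A_{\geq r}$, gives $H^i_{\fm}(A)=0$ for
$i\neq d$ and $\dim H^d_{\fm}(A)_n=\dim A_{-n-\ell}$. So Theorem \ref{thm5.1}(4)
reads
$$H_A(t)=(-1)^d\,t^{-\ell}H_A(t^{-1}).$$
Let $\delta=\GKdim A$. Comparing the coefficients of $(1-t)^{-\delta}$ in the
expansions at $t=1$ gives $(-1)^{d+\delta}=1$.
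\end{proof}

Let $A$ be as in Corollary \ref{cor0.3}. Then $\cT:=D^b(coh(\X))$ has a Serre
functor $S$, and $\fpcy(\cT)=d-1$ by \cite[Theorem 4.5(1)]{CG}. Put
$\omega=S\circ[1-d]$. The fp Kodaira and fp anti-Kodaira dimensions of \cite{CG}
are the growth exponents
$$\fpk^{\pm 1}(\cT,\cO)=\lim_{m}\ \limsup_{n\to\infty}\
\log_n\dim\Hom_{\cT}(\cO,\omega^{\pm mn}\cO),$$
where the positive integers $m$ are ordered by divisibility.

\begin{proof}[Proof of Corollary \ref{cor0.3}]
Provided that $H_A(t)$ is rational, \cite[Theorem 4.5]{CG} states that
$$\big(\fpk(\cT,\cO),\ \fpk^{-1}(\cT,\cO)\big)=
\begin{cases}
(-\infty,\ \GKdim A-1) & \text{if } \ell>0,\\
(0,\ 0) & \text{if } \ell=0,\\
(\GKdim A-1,\ -\infty) & \text{if } \ell<0.
\end{cases}$$
By Corollary \ref{cor0.2}, the proviso always holds, and $\GKdim A-1$ is an integer
congruent to $d-1$ modulo $2$. Since $\Hom_A(\Bbbk,A)=0$, the algebra $A$ is
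infinite dimensional, so this integer is nonnegative.
\end{proof}

\section{Appendix A: Proof of Lemma \ref{lem4.3} in positive characteristic}
\label{sec6}

Let $\operatorname{char}\Bbbk=p>0$. The hypotheses of Lemma \ref{lem4.3}, and the
Euler characteristics in its conclusion, are preserved by extension of the base
field. So we may assume that $\Bbbk$ is perfect. Let $W_r$ be the ring of
$p$-typical Witt vectors of length $r$ over $\Bbbk$.

We use the following standard facts about the topological Hochschild homology of a
small $\Bbbk$-linear dg category $\cC$. See \cite{HM} for the computations over
$\Bbbk$ and the cofibre sequence, \cite{BM} for Morita invariance, cyclic
invariance and the trace map, and \cite{AMN} for the module structures.

\begin{enumerate}
\item[(T1)]
$\THH(\cC)$ is a Morita invariant $\THH(\Bbbk)$-module in cyclotomic spectra,
natural in $\cC$. One has $\pi_*\THH(\Bbbk)=\Bbbk[u]$ with $u$ of degree $2$, and
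$\THH(\cC)/u\simeq\HH(\cC)$.
\item[(T2)]
Put $\TR^r(\cC)=\THH(\cC)^{C_{p^{r-1}}}$ for $r\geq 1$, and $\TR^0(\cC)=0$. There
are natural cofibre sequences of $\TR^r(\Bbbk)$-modules
$$\THH(\cC)_{hC_{p^{r-1}}}\to \TR^r(\cC)\to \TR^{r-1}(\cC).$$
\item[(T3)]
$\pi_0\TR^r(\Bbbk)=W_r$. The maps from this ring to $\pi_0\TR^{r-1}(\Bbbk)$ and to
$\pi_0\THH(\Bbbk)=\Bbbk$ are the restriction and the iterated Frobenius of Witt
vectors. Both are surjective.
\item[(T4)]
There is a natural trace map $K_0(\perf(\cC))\to\pi_0\TR^r(\cC)$. For $\cC=\Bbbk$ it
is the unit map $\Z\to W_r$.
\end{enumerate}

From now on, $\cA\to\cQ$ is as in Lemma \ref{lem4.3}.

\begin{lemma}
\label{lem6.1}
The number $B:=\sum_{j\leq 0}\dim_{\Bbbk}\pi_j\THH(\cQ)$ is finite.
\end{lemma}

\begin{proof}
As in \eqref{E4.2.1}, hypothesis (a) and cyclic invariance give
$$\THH(\cQ)\simeq\THH(\cQ;\cQ\Lt_{\cA}\cQ)\simeq\THH(\cA;\cQ).$$
The last spectrum is the realization of a cyclic bar construction. Each of its terms
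is a sum of smash products of one morphism spectrum of $\cQ$ with morphism spectra of
$\cA$. The former is $(-c)$-connective by hypothesis (b), and the latter are
connective. Hence $\pi_j\THH(\cQ)=0$ for $j<-c$.

By (T1), there are exact sequences of vector spaces
$$\pi_{j-2}\THH(\cQ)\to\pi_j\THH(\cQ)\to\HH_j(\cQ).$$
Hypothesis (c) and induction on $j$ show that each $\pi_j\THH(\cQ)$ is finite
dimensional.
\end{proof}

\begin{lemma}
\label{lem6.2}
For all $r\geq 1$, the $W_r$-module $\pi_0\TR^r(\cQ)$ has length at most $rB$.
\end{lemma}

\begin{proof}
Let $G=C_{p^{r-1}}$. Since $\THH(\cQ)$ is bounded below, there is a convergent
spectral sequence of $W_r$-modules
$$E^2_{i,j}=H_i(G,\pi_j\THH(\cQ))\Longrightarrow\pi_{i+j}\big(\THH(\cQ)_{hG}\big).$$
The ring $W_r$ acts on $E^2$ through the surjection $W_r\to\Bbbk$ of (T3), so length
equals dimension on this page. The periodic resolution for the cyclic group $G$ shows
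that $\dim H_i(G,Y)\leq\dim Y$ for every $\Bbbk G$-module $Y$. Only the terms
$E^2_{i,-i}$ with $i\geq 0$ contribute to $\pi_0$. So $\pi_0(\THH(\cQ)_{hG})$ has
length at most $B$, independently of $r$. The assertion follows from (T2), (T3) and
induction on $r$.
\end{proof}

\begin{proof}[End of the proof of Lemma \ref{lem4.3}]
Let $\Lambda$ be the matrix $\big(\eu(U_i\Lt_{\cQ}V_j)\big)_{n\times n}$. After passing
to a square submatrix, it is enough to show that $\det\Lambda\neq 0$ implies $n\leq B$.
Let $v$ be the $p$-adic valuation of $\det\Lambda$.

By (T4), the objects $U_i$ define a $W_r$-linear map $W_r^n\to\pi_0\TR^r(\cQ)$. The
functors $-\Lt_{\cQ}V_j:\perf(\cQ)\to\perf(\Bbbk)$ define a $W_r$-linear map
$\pi_0\TR^r(\cQ)\to W_r^n$. By naturality of the trace, the composite
$$W_r^n\to\pi_0\TR^r(\cQ)\to W_r^n$$
is given by $\Lambda$. By the Smith normal form of $\Lambda$, its cokernel has length at
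most $v$, so its image has length at least $rn-v$. Lemma \ref{lem6.2} gives
$$rn-v\leq rB\quad\text{for all } r\geq 1.$$
Dividing by $r$ and letting $r\to\infty$, we obtain $n\leq B$.
\end{proof}

\end{document}
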